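\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[letterpaper,margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathscr X}
\newcommand{\YY}{\mathscr Y}
\newcommand{\sA}{\mathsf A}
\newcommand{\sX}{\mathsf X}
\DeclareMathOperator{\sech}{sech}

\title[Slowly shrinking bubbles]{Slowly shrinking bubbles: non-uniqueness of tangent maps at infinity for harmonic maps into the round sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A stationary harmonic map on Euclidean space with bounded normalized energy has homogeneous tangent maps at infinity. For real-analytic targets, Simon's method shows that the tangent map is unique if the rescalings converge smoothly away from the origin. We show that without this hypothesis uniqueness fails, even for the round sphere. There is a stationary harmonic map $\RR^4\to S^3$, smooth outside one point, with a continuum of pairwise non-congruent tangent maps at infinity. Two thin bubbles take turns shrinking, and their weak interaction with the rest of the map moves it back and forth forever.
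\end{abstract}

\maketitle

\section{Introduction}

This paper shows that a stationary harmonic map into a round sphere \emph{need not} have a unique tangent map at infinity. Recall that $u\in W^{1,2}_{\rm loc}(\RR^n,N)$, with $N$ a closed Riemannian manifold, is \emph{stationary harmonic} if it is critical for the Dirichlet energy under variations in both the target and the domain. For such a map the normalized energy
\begin{equation}
\Theta(r)=r^{2-n}\int_{B_r}|\nabla u|^2
\end{equation}
is non-decreasing. If it is bounded, then every sequence $r_i\to\infty$ has a subsequence along which $u(r_i\,\cdot)$ converges weakly in $W^{1,2}_{\rm loc}$. The limit is homogeneous of degree zero and is called a \emph{tangent map at infinity}. By work of Lin \cite{Lin}, any energy lost in the limit is carried by an $(n-2)$-rectifiable defect measure. Tangent maps at a point are defined in the same way, with $r_i\to0$. See \cite{Hardt} for a survey.

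Does the tangent map depend on the sequence? The known answers turn on the regularity of the target. If $N$ is real-analytic and the rescalings converge smoothly away from the origin, uniqueness follows by the method of Simon \cite{Simon}. Caniato and Parise \cite{CP} gave a new approach for energy minimizers, which also treats tangent maps at infinity. In the other direction, White \cite{White} constructed smooth targets for which tangent maps at an isolated singularity are not unique, and Hirsch \cite{Hirsch} did so for minimizing $p$-harmonic maps. In these examples, and in the related examples of winding bubbles \cite{Topping,EM}, the oscillation is built into a non-analytic target metric. This leaves the question of whether uniqueness survives the concentration of energy when the target is analytic, and above all when it is a round sphere, where there is no metric to design. We answer that question at infinity.

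Identify $\RR^4$ with $\CC^2$ and regard $S^3$ as the unit sphere of $\CC\times\RR\times\RR$. For an integer $d\geq2$ and $y\in\RR$, put
\begin{equation}\label{e:Omega}
\Omega_y(z_1,z_2)=\left(\frac{2\zeta}{|\zeta|^2+1},\frac{|\zeta|^2-1}{|\zeta|^2+1},0\right),\qquad \zeta=\Big(e^{-y}\frac{z_2}{z_1}\Big)^d.
\end{equation}

\begin{theorem}\label{t:main}
There is $d_0$ with the following property. For every integer $d\geq d_0$ and every compact interval $I\subset\RR$, there is a stationary harmonic map $u$ from Euclidean $\RR^4$ to the round sphere $S^3$, smooth on $\RR^4\setminus\{0\}$ and with $\Theta\leq24\pi^2d$, whose set of tangent maps at infinity is exactly $\{\Omega_y:y\in I\}$.
\end{theorem}

\begin{remark}
The maps $\Omega_y$, $y\geq0$, are pairwise inequivalent under isometries of the domain and the target. Indeed,
\[
\max_{|z|=1}|\nabla\Omega_y|^2=8d^2\max_t\sech^2(dt)\cosh^2(t+y)
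\]
is strictly increasing in $y\geq 0$. The proof also shows that, unless $I$ is a point, $u$ has no limit at infinity along any ray from the origin outside $\{z_1z_2=0\}$.
\end{remark}

\begin{remark}
Adding dummy variables and composing with a totally geodesic embedding gives examples $\RR^n\to S^p$ for all $n\geq4$ and $p\geq3$. We make no claim about energy minimizers, or about tangent maps at a finite point; see \S\ref{s:questions}.
\end{remark}

Here is the idea. On each large sphere, $u$ resembles $\Omega_y$ with two thin bubbles of the opposite orientation attached along the circles $\{z_2=0\}$ and $\{z_1=0\}$. As the radius grows, the interaction between the pieces makes both bubbles shrink, and it pushes $y$ toward half the logarithm of the ratio of their widths. Left alone, the bubbles would shrink before they could move $y$ appreciably. However, when a bubble reaches a certain width of order $1/m$, it becomes marginally unstable to a ripple of frequency $m$ in the fourth coordinate of the target. A small ripple of this kind holds the bubble at that width for as long as we like. We then release the bubble and capture it with the next frequency. Choosing which bubble to release at each step, we steer $y$ as we please. The interaction has size $m^{-d}$, while our linear estimates lose only fixed powers of $m$. So the construction is perturbative when $d$ is large.

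Several ingredients have precedents. Concentrating pairs of oppositely oriented bubbles appear in the axially symmetric maps of Hardt, Lin, and Poon \cite{HLP}. The interaction between equivariant bubbles is familiar from wave maps; see Jendrej and Lawrie \cite{JL}. Gustafson, Nakanishi, and Tsai \cite{GNT} found harmonic map flows on the plane whose scale oscillates forever, driven there by the tail of the initial data. Eigenvalues that cross zero as a solution concentrates on a curve are known from the work of Malchiodi and Montenegro \cite{MM}, where they are resonances to be avoided. Our last step is the usual gluing of broken trajectories in Morse theory \cite{Schwarz}. None of these results is needed below, and the proof relies only on standard linear theory.

We study the model maps in \S\ref{s:model} and reduce the problem to finitely many equations in \S\ref{s:reduction}. We carry out one release and capture in \S\ref{s:connections} and prove Theorem \ref{t:main} in \S\ref{s:example}.

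\section{The Model Maps: Chains of Three Bubbles}\label{s:model}

\subsection{Description and Basic Estimates}

Fix $d$ and $I$, let $Y=1+\max_{y\in I}|y|$, and fix an integer $K$ that is large in terms of $d$ and $Y$. Call a pair $(m,k)$ of positive odd multiples of $K$ \emph{admissible} if $|\frac12\log(k/m)|\leq Y-\frac12$. All statements below concern admissible pairs with $m$ large, and $o(1)$ refers to $m\to\infty$. Constants $C,c>0$, and those implied by $O(\cdot)$ and $\asymp$, may depend on $d$, $Y$, and $K$. Set
\[
m'=m+2K,\qquad \delta=m^{-d/2}.
\]
We write $A\lesssim B$, or $A=\OO(B)$, if $|A|\leq Cm^pB$ with an \emph{absolute} exponent $p$. Only finitely many such estimates occur. Hence we may choose $d_0$ so large that every quantity below which is $\OO(\delta^{1/10})$ tends to zero.

On the unit sphere of $\CC^2$ use the coordinates $\varphi_j=\arg z_j$ and $s=\log|z_2/z_1|$. Put
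\[
\sigma=|z_2|^2=\frac{e^{2s}}{1+e^{2s}},\qquad w=\sigma(1-\sigma),\qquad\text{so that}\quad \sigma'=2w,\quad |w'|\leq2w.
\]
The volume form is $w\,ds\,d\varphi_1d\varphi_2$, and
\[
w\Delta=\partial_s^2+\sigma\,\partial_{\varphi_1}^2+(1-\sigma)\,\partial_{\varphi_2}^2 .
\]
We write $\langle\cdot,\cdot\rangle$ for the $L^2(S^3)$ inner product divided by $4\pi^2$.

Let $Q(t)=2\arctan e^{dt}$, so that $Q'=d\sin Q=d\sech(dt)$. Let $\vartheta=d(\varphi_2-\varphi_1)$ and $\iota_i=(-1)^{i-1}$. For $q\in\RR^3$ define
\begin{equation}
\alpha=\alpha_q(s)=\sum_{i=1}^3\iota_i\,Q(s-q_i),\qquad U=U_q=(e^{i\vartheta}\sin\alpha,\cos\alpha,0).
\end{equation}
We always have $|q_1+\log m|+|q_3-\log m|\leq C$ and $|q_2|\leq Y+1$. Off the two circles $\{z_1z_2=0\}$, an orthonormal frame of $U^\perp$ is
\[
E_1=(e^{i\vartheta}\cos\alpha,-\sin\alpha,0),\qquad E_2=(ie^{i\vartheta},0,0),\qquad E_3=(0,0,1).
\]
We call $E_1,E_2$ \emph{tangential} and $E_3$ \emph{normal}. Set $S_i=\sech d(s-q_i)$ and
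\begin{gather*}
Z_i=\partial_{q_i}U=-\iota_i\,d\,S_iE_1,\qquad W_x=\frac{2d^2\sech^2d(s-x)}{w},\\
M(x)=d^2\int_\RR\sech^2(dt)\,w(t+x)\,dt,\qquad F_i=8d^2e^{-d(q_{i+1}-q_i)}\quad(i=1,2).
\end{gather*}
Then $F_i\asymp\delta^2$, $|M'|\leq 2M$, $M(q_1)\asymp M(q_3)\asymp m^{-2}$, and $M(q_2)\asymp1$.

\begin{remark}\label{r:smooth}
Consider rotations in the plane spanned by $(e^{i\vartheta},0,0)$ and $(0,1,0)$. The rotation through $Q(s-q_i)$ is a smooth function of $e^{-q_i}z_2/z_1\in\CC$ with bounded derivatives. The rotation through $\pi-Q(s-q_i)$ is such a function of the reciprocal. It follows that $U_q$, and the rotation through $\alpha_q-\alpha_{\tilde q}$, are smooth on all of $S^3$. Their derivatives of any fixed order, in space and in the parameters, are $\OO(1)$. The latter rotation carries the frame of $U_{\tilde q}$ to that of $U_q$. We use it to identify the bundles $U_q^\perp$ for different $q$.
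\end{remark}

\begin{lemma}[interaction]\label{l:chain}
Let $G=(F_1,F_2-F_1,-F_2)$ and $\mathcal T_q=\Delta U+|\nabla U|^2U$.
\begin{enumerate}[(i)]
\item Both $\alpha_s^2$ and $d^2\sin^2\alpha$ equal $d^2\sum_i S_i^2+\OO(\delta^2w)$. Hence $|\nabla U|^2=\sum_i W_{q_i}+\OO(\delta^2)$. These estimates may be differentiated in $q$.
\item $\langle Z_i,Z_i\rangle=M(q_i)$, and $\langle Z_i,Z_j\rangle=\OO(\delta^2)$ for $i\neq j$.
\item $\mathcal T_q=\OO(\delta^2)$ is tangential, and $\langle\mathcal T_q,Z_i\rangle=G_i+\OO(\delta^4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
From $\sech t\leq2e^{-|t|}$ we get $S_iS_j\lesssim\delta^2w$ for $i\neq j$, and $S_1S_3\lesssim\delta^4w$. Since $w|\nabla U|^2=\alpha_s^2+d^2\sin^2\alpha$, the addition formula for the sine gives (i), and (ii) is immediate.

Write $Q_j=Q(s-q_j)$. We have $\mathcal T_q=w^{-1}RE_1$, where
\[
R=\alpha_{ss}-\tfrac{d^2}2\sin2\alpha=d^2\sum_{l\neq j}\iota_j\sin(2Q_j)S_l^2+O(S_1S_2S_3),
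\]
because $Q''=\frac{d^2}2\sin2Q$ and $\cos2Q_l=1-2S_l^2$. Thus $\mathcal T_q=\OO(\delta^2)$. In $\langle\mathcal T_q,Z_i\rangle=-\iota_id\int RS_i\,ds$, all terms are $\OO(\delta^4)$ except those with $l=i$ and $j=i\pm1$. Now $|\sin2Q(t)\mp4e^{\pm dt}|\leq Ce^{\pm2dt}$ on $\RR$, and $\int e^{\pm t}\sech^3t\,dt=2$. So, up to $O(\delta^4)$, the term $j=i+1$ contributes $F_i$ and the term $j=i-1$ contributes $-F_{i-1}$.
\end{proof}

All maps and sections below are required to be equivariant under a finite group, generated by the following three symmetries of $U_q$. The two shifts $(\varphi_1,\varphi_2)\mapsto(\varphi_1+\pi/K,\varphi_2\pm\pi/K)$ act on the target by rotating $\CC$ through the corresponding change of $\vartheta$ and reversing $E_3$. The reflection $\varphi\mapsto-\varphi$ acts by conjugating $\CC$. For a section $V=f_1E_1+f_2E_2+nE_3$, equivariance means that
\begin{equation}\label{e:fourier}
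f=f_1+if_2=\sum_{\mu} f_\mu(s)e^{i\mu\cdot\varphi},\qquad n=\sum_{\mu} n_\mu(s)\cos(\mu\cdot\varphi),
\end{equation}
with real coefficients and $\mu\in(K\mathbb Z)^2$. Here $(\mu_1+\mu_2)/K$ is even in the first sum and odd in the second. The harmonic map operator preserves equivariance.

\subsection{Spectral Theory for the Model Maps}

For a positive integer $\mu$, let $\Lambda_\mu(x)$ be the lowest eigenvalue of $-\Delta-W_x$ on functions of the form $g(s)\cos\mu\varphi_1$. It is simple. Let $\Psi_{\mu,x}$ be the eigenfunction of unit norm with $g>0$. The Rayleigh quotient is
\begin{equation}\label{e:rayleigh}
\int\Big(g'^2+\big(\mu^2\sigma-2d^2\sech^2d(s-x)\big)g^2\Big)ds\bigg/\int wg^2\,ds .
\end{equation}
Circles have zero capacity in $S^3$, so here and below it is enough to test with functions of compact support in $s$. We use the classical fact that on $L^2(\RR)$
\begin{equation}\label{e:PT}
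\operatorname{spec}\big(-\partial_t^2-2d^2\sech^2(dt)\big)=\{-d^2\}\cup[0,\infty),
\end{equation}
where $-d^2$ is a simple eigenvalue with eigenfunction $\sech(dt)$.

\begin{lemma}[thresholds]\label{l:threshold}
For large $\mu$, the function $\Lambda_\mu$ has a unique zero $x_\mu$, and $x_\mu+\log\mu$ converges as $\mu\to\infty$. For $|x-x_\mu|\leq1/10$,
\begin{equation}\label{e:Lambda}
\Lambda_\mu'(x)=2\mu^2\big(1+O(|x-x_\mu|)\big).
\end{equation}
The distance $\ell=x_m-x_{m'}$ satisfies $c/m\leq\ell=o(1)$. If $\mu\asymp m$ and $|x-x_\mu|\leq1/10$, then $\Lambda_\mu(x)$, $\Psi_{\mu,x}$, and their derivatives of any fixed order are $\OO(1)$, and
\begin{equation}\label{e:decay}
|\Psi_{\mu,x}|\lesssim\min\{1,e^{-d(s-x)}\}.
\end{equation}
\end{lemma}

\begin{proof}
Substitute $s=t+x$ in \eqref{e:rayleigh} and differentiate in $x$ at the minimizer. This gives $\Lambda_\mu'\int wg^2=\int(2\mu^2w-\Lambda_\mu w')g^2$, so
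\[
|\Lambda_\mu'-2\mu^2|\leq2|\Lambda_\mu|.
\]
Hence there is at most one zero. Within distance $1/10$ of it, \eqref{e:Lambda} holds and $|\Lambda_\mu|\leq\mu^2/2$.

Next, $\Lambda_\mu(x)\geq0$ if and only if $\mu^2e^{2x}\geq\kappa(x)$, where
\[
\kappa(x)=\sup_{g\in C_c^\infty}\ \int\big(2d^2\sech^2(dt)g^2-g'^2\big)dt\bigg/\int\frac{e^{2t}g^2}{1+e^{2t+2x}}\,dt .
\]
The function $\kappa$ is finite and non-decreasing. By \eqref{e:PT} it has a positive lower bound. So it has a limit $\kappa_\infty>0$ as $x\to-\infty$. It follows that $x_\mu$ exists and that $x_\mu+\log\mu\to\frac12\log\kappa_\infty$. In particular $\ell\to0$. Since $\sigma\geq w$, we have $\Lambda_{m'}(x_m)\geq m'^2-m^2$, and \eqref{e:Lambda} gives $\ell\geq c/m$.

By \eqref{e:PT}, the second eigenvalue of \eqref{e:rayleigh} is at least $\mu^2$. The derivative bounds now follow from perturbation theory and elliptic estimates. Finally, $g''=(\mu^2\sigma-\Lambda_\mu w-2d^2\sech^2d(s-x))g\geq d^2g$ for $s\geq x+C$. As $g$ is bounded, the maximum principle gives \eqref{e:decay}.
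\end{proof}

We treat two cases in parallel. In the \emph{moving case}, set $J=\{0,1,2\}$ and
\[
\mathcal Q=\{q:\ x_{m'}-m^{-2}<q_1<x_m+m^{-2},\ \ |q_2|<Y,\ \ |q_3+x_k|<m^{-2}\}.
\]
In the \emph{static case}, set $J=\{0,2\}$ and replace $x_{m'}$ by $x_m$ in $\mathcal Q$. Define
\[
(\psi_0,\lambda_0)=(\Psi_{m,q_1},\Lambda_m(q_1)),\qquad(\psi_1,\lambda_1)=(\Psi_{m',q_1},\Lambda_{m'}(q_1)),\qquad\lambda_2=\Lambda_k(-q_3),
\]
and let $\psi_2$ be $\Psi_{k,-q_3}$ with $z_1$ and $z_2$ exchanged. The \emph{slow modes} are $Z_1,Z_2,Z_3$ and $\psi_jE_3$ for $j\in J$. Let $\mathcal K_q$ be their span. The inverse of their Gram matrix is $\OO(1)$. With $P$ the projection onto $U^\perp$, the Jacobi operator is $H_qV=-P\Delta V-|\nabla U|^2V$. It preserves the splitting into tangential and normal sections.

\begin{lemma}[spectral gap]\label{l:gap}
For $q\in\mathcal Q$, we have $H_qZ_i=\OO(\delta^2)$ and $(H_q-\lambda_j)\psi_jE_3=\OO(\delta^2)$ uniformly on $S^3$, and
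\begin{equation}\label{e:HF}
\langle\psi_j^2,\partial_{q_i}|\nabla U|^2\rangle=-\partial_{q_i}\lambda_j+\OO(\delta^2).
\end{equation}
The compression of $H_q$ to the orthogonal complement of $\mathcal K_q$ has no spectrum in $(-1,1)$.
\end{lemma}

\begin{proof}
We have $wH_q(S_iE_1)=2d^2(S_i^2-\sin^2\alpha)S_iE_1=\OO(\delta^2w)$. By \eqref{e:decay}, $(W_{q_2}+W_{q_3})\psi_j=\OO(\delta^2)$ for $j=0,1$, and likewise $(W_{q_1}+W_{q_2})\psi_2=\OO(\delta^2)$. Together with Lemma \ref{l:chain}(i), the bound $|\partial_xW_x|\leq2dW_x$, and the formula $\Lambda_\mu'=-\langle\Psi_{\mu,x}^2,\partial_xW_x\rangle$, this proves the first assertions. In particular, $H_q$ differs by $\OO(\delta^2)$ in operator norm from an operator that preserves $\mathcal K_q$ and its complement. It remains to count eigenvalues in each Fourier mode of \eqref{e:fourier}.

\emph{Tangential sections.} The quadratic form is the integral, with respect to $ds\,d\varphi/4\pi^2$, of
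\[
|f_s|^2+\sigma|f_{\varphi_1}-id\cos\alpha\,f|^2+(1-\sigma)|f_{\varphi_2}+id\cos\alpha\,f|^2-d^2\sin^2\alpha\,f_1^2-\alpha_s^2f_2^2 .
\]
Replacing $\alpha_s^2$ by $d^2\sin^2\alpha$ changes the operator by $\OO(\delta^2)$ and decouples the modes. For $\mu=0$ the form is $\int(g'^2+d^2\cos2\alpha\,g^2)ds$. The distances between the $q_i$ tend to infinity. So \eqref{e:PT} and a slowly varying partition of unity bound this form below by $\frac{d^2}2\int g^2\geq2d^2\int wg^2$ on a subspace of codimension three. Thus there are three eigenvalues of size $\OO(\delta^2)$, accounted for by the $Z_i$, and the rest are at least $2d^2$. For $\mu\neq0$ the potential increases by
\[
\sigma\mu_1(\mu_1-2d\cos\alpha)+(1-\sigma)\mu_2(\mu_2+2d\cos\alpha)\geq K^2w/2,
\]
so all eigenvalues exceed $2$.

\emph{Normal sections.} Up to $\OO(\delta^2w)$, the potential is $\sigma\mu_1^2+(1-\sigma)\mu_2^2-2d^2\sum_i S_i^2$. If $\mu_1\mu_2\neq0$, this is at least $K^2-6d^2$, and all eigenvalues exceed $2$. Consider a mode $(\mu,0)$, where $\mu$ is a positive odd multiple of $K$. Since $K$ is large, $2d^2(S_2^2+S_3^2)\leq K^2\sigma/2$. By \eqref{e:PT}, the second eigenvalue is then at least $\mu^2/2-1$. The first eigenvalues $\tilde\lambda_\mu$ satisfy
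\begin{equation}\label{e:spacing}
\tilde\lambda_{\mu'}-\tilde\lambda_\mu\geq\mu'^2-\mu^2\qquad(\mu'>\mu),
\end{equation}
because $\sigma\geq w$. If the mode contains some $\psi_j$ with $j\in J$, then $\tilde\lambda_\mu=\lambda_j+\OO(\delta^2)$, since $\lambda_j=o(m^2)$. This eigenvalue is accounted for by $\psi_j$. On $\mathcal Q$ we have $\lambda_0\leq C$. We also have $\lambda_1\geq-C$ in the moving case and $\lambda_0\geq-C$ in the static case. Hence \eqref{e:spacing} gives $|\tilde\lambda_\mu|\geq m$ for every other $\mu$. The modes $(0,\mu)$ are handled in the same way.
\end{proof}

\section{The Reduction: Equations for the Slow Modes}\label{s:reduction}

\subsection{Description and Linear Theory}

Let $\tau=\log|z|$, $D=\partial_\tau^2+2\partial_\tau$, and $\Box=D+\Delta$. We continue to write $\nabla$ for the gradient on $S^3$, and put $\bar\nabla=(\partial_\tau,\nabla)$. A map $u:\RR^4\setminus\{0\}\to S^3$ is harmonic if and only if
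\begin{equation}\label{e:HM}
\Box u+|\bar\nabla u|^2u=0\quad\text{on }\RR\times S^3 .
\end{equation}
Let $\YY$ be the space of bounded continuous sections over $\RR\times S^3$, with the supremum norm. Let $\XX$ be the space of sections $V\in C^1_b$ for which $\Box V$ is bounded and continuous, with norm $\|V\|_{C^1}+\|\Box V\|_{C^0}$. A solution of \eqref{e:HM} with bounded gradient is smooth, with bounded derivatives of all orders. We call it \emph{regular} if the linearization $L_u:\XX\to\YY$ of \eqref{e:HM}, acting on equivariant sections of $u^\perp$, is onto.

We consider $C^2$ paths $q:\RR\to\mathcal Q$ and $a:\RR\to\RR^J$ with
\begin{equation}\label{e:slow}
\|q'\|_{C^1}\lesssim\delta^2,\qquad\|a\|_{C^2}\lesssim\delta .
\end{equation}
The implied constants come from the explicit paths of \S\ref{s:connections}. In the operator $D-H_q$, we let $D$ act on components in the frame $E_1,E_2,E_3$. Let $e_l=e_l(q)$ denote the slow modes.

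\begin{lemma}\label{l:linear}
The map
\[
(v,\gamma)\mapsto\Big((D-H_q)v+\sum_l\gamma_le_l,\ \big(\langle v,e_l\rangle\big)_l\Big)
\]
is an isomorphism $\XX\times C^0_b\to\YY\times C^2_b$, and its inverse is $\OO(1)$.
\end{lemma}

\begin{proof}
First let $q$ be constant. The second component prescribes the part of $v$ in $\mathcal K_q$, and $\gamma$ absorbs the part of the equation in $\mathcal K_q$. For real $|\lambda|\geq1$, the Green's function of $D-\lambda$ on $\RR$ is bounded by $Ce^{-c|\tau|}$, uniformly in $\lambda$. By Lemma \ref{l:gap}, the remaining equation therefore has a unique solution in $L^\infty(\RR;L^2(S^3))$. Interior $W^{2,p}$ estimates bound it in $\XX$ at the cost of a factor $\OO(1)$.

In general we freeze coefficients. Split the data by a partition of unity on intervals of length $1/\delta$. Solve for each piece with $q$ frozen at the center of its interval. Multiply the solution by a cutoff which equals $1$ on that interval and is supported in its double, and sum. The derivatives of the cutoffs and the oscillation of $q$ on their supports are $\OO(\delta)$. So we have a right inverse up to an error $\OO(\delta)$, which a Neumann series removes. Applying the frozen estimate to cut-off solutions gives injectivity.
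\end{proof}

\subsection{The Reduced Equations}

We look for solutions of the form
\begin{equation}\label{e:ansatz}
u=\rho\,U_q+V,\qquad\rho=\sqrt{1-|V|^2},\qquad V=\sum_{j\in J}a_j\psi_jE_3+v,\qquad v(\tau)\perp\mathcal K_{q(\tau)} .
\end{equation}
Measure variations $(\hat q,\hat a)$ of a path in the norm $\delta^{-1}\|\hat q\|_{C^0}+\delta^{-2}\|\hat q'\|_{C^1}+\delta^{-1}\|\hat a\|_{C^2}$. We say that a $C^1$ function of $(q,a)$, with values in a Banach space, is $\OO_1(\delta^p)$ if it and its differential are $\OO(\delta^p)$.

\begin{proposition}\label{p:reduction}
Given $(q,a)$ as in \eqref{e:slow}, there is a unique $v\perp\mathcal K_q$ with $\|v\|_\XX\leq\delta$ such that $P(\Box u+|\bar\nabla u|^2u)\in\mathcal K_q$ for all $\tau$. It satisfies $v=\OO_1(\delta^2)$. The resulting map $u$ solves \eqref{e:HM} if and only if
\begin{align}
M(q_i)Dq_i+G_i(q)-\tfrac12\sum_{j\in J}a_j^2\,\partial_{q_i}\lambda_j&=\mathcal E_i(q,a)&&(i=1,2,3),\label{e:redq}\\
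Da_j-\lambda_j(q)a_j&=\mathcal E'_j(q,a)&&(j\in J),\label{e:reda}
\end{align}
where $\mathcal E_i=\OO_1(\delta^4)$ and $\mathcal E_j'=\OO_1(\delta^3)$ in $C_b^0(\RR)$. The construction commutes with translations in $\tau$. If the linearization of \eqref{e:redq}--\eqref{e:reda} at a solution maps $C^2_b$ onto $C^0_b$ with a bounded right inverse, then $u$ is regular.
\end{proposition}

\begin{proof}
The left side of \eqref{e:HM} is orthogonal to $u$, so it vanishes if its projection $\mathcal F$ onto $U^\perp$ does. Direct computation gives
\begin{align*}
\mathcal F&=(D-H_q)V+P\Box U+2\bar\nabla\rho\cdot\bar\nabla U+\mathcal N,\\
\mathcal N&=(\rho-1)P\Box U+\big(|\bar\nabla u|^2-|\nabla U|^2\big)V-\alpha_\tau^2\,(V\cdot E_1)E_1 .
\end{align*}
The second and third terms of $\mathcal F$ are tangential. If $V^\top$ is the tangential part of $V$, then $\big||\bar\nabla u|^2-|\nabla U|^2\big|\lesssim\delta^4+\|V^\top\|_{C^1}+\|V\|_{C^1}^2$.

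Each error $\OO(\delta^p)$ in Lemmas \ref{l:chain} and \ref{l:gap} is in fact $\OO_1(\delta^p)$. Indeed, it is a smooth function of $q$ whose derivatives of order $p\leq4$ are $\OO(1)$. Taylor's formula on a cube of side $\delta$ then shows that its gradient is $\OO(\delta^{p-1})$. Consequently
\begin{align*}
P\Box U&=\textstyle\sum_i(Dq_i)Z_i+\mathcal T_q+\OO_1(\delta^4),\\
(D-H_q)(a_j\psi_jE_3)&=(Da_j-\lambda_ja_j)\psi_jE_3+\OO_1(\delta^3).
\end{align*}
Modulo $\mathcal K_q$, the expression $\mathcal F-(D-H_q)v$ is thus $\OO_1(\delta^2)$ at $v=0$. On the ball $\|v\|_\XX\leq\delta$ its Lipschitz constant is $\OO(\delta)$. Lemma \ref{l:linear} and the contraction principle give a unique $v$, and $v=\OO_1(\delta^2)$. The normal part of the source is now $\OO_1(\delta^3)$. The operator of Lemma \ref{l:linear} respects the splitting, so $v\cdot E_3=\OO_1(\delta^3)$.

It remains to pair $\mathcal F$ with the slow modes. Differentiating $\langle v,e_l\rangle=0$ gives
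\[
\langle(D-H_q)v,e_l\rangle=-2\langle\partial_\tau v,\partial_\tau e_l\rangle-\langle v,De_l\rangle-\langle v,H_qe_l\rangle=\OO_1(\delta^4).
\]
The normal part of $\mathcal N$ is $\OO_1(\delta^3)$, so pairing with $\psi_jE_3$ gives \eqref{e:reda}. The tangential part of $\mathcal N$ is $\OO_1(\delta^4)$. With $n=\sum a_j\psi_j$ we have $2\bar\nabla\rho\cdot\bar\nabla U=-\nabla(n^2)\cdot\nabla U+\OO_1(\delta^4)$. Integrating by parts,
\[
-\langle\nabla(n^2)\cdot\nabla U,Z_i\rangle=\big\langle n^2,\ \mathcal T_q\cdot Z_i+\tfrac12\partial_{q_i}|\nabla U|^2\big\rangle=-\tfrac12\sum_ja_j^2\,\partial_{q_i}\lambda_j+\OO_1(\delta^4).
\]
Here we used \eqref{e:HF}, and the cross terms vanish because the $\psi_j$ have different frequencies. With Lemma \ref{l:chain}, this gives \eqref{e:redq}.

For the last statement, let $h\in\YY$. For small $\varepsilon$, the same contraction solves $\mathcal F-\varepsilon h\in\mathcal K_q$, with $C^1$ dependence on $\varepsilon$. The implicit function theorem then solves the perturbed reduced equations. This gives a $C^1$ curve of maps with $\mathcal F=\varepsilon h$, whose velocity $\hat u$ at $\varepsilon=0$ satisfies $PL_u\hat u=h$. Since $P:u^\perp\to U^\perp$ is an isomorphism, $L_u$ is onto.
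\end{proof}

\section{The Connections: Release and Capture}\label{s:connections}

\subsection{Description of the Approximate Orbit}

Let
\[
q^*=q^*(m,k)=\big(x_m,\ \tfrac12(x_m-x_k),\ -x_k\big).
\]
By Lemma \ref{l:threshold}, $q_2^*=\frac12\log(k/m)+o(1)$. At $q^*$ we have $F_1=F_2=:F^*$. Put $M^*=M(x_m)$ and
\[
\nu=m\sqrt{F^*/(2M^*)},\qquad\epsilon=\nu/m^2,\qquad\beta=2d\,\epsilon\,M^*/M(q_2^*).
\]
Each of $\nu,\epsilon,\beta$ is both $\lesssim\delta$ and $\gtrsim\delta$. Rescale by
\[
t=\nu\tau,\qquad q=q^*+\epsilon X,\qquad a_j=\sqrt{F^*}A_j/m .
\]
A dot denotes $\partial_t$, and $\mathcal D=\partial_t+\frac\nu2\partial_t^2=D/(2\nu)$. Equations \eqref{e:redq}--\eqref{e:reda} become
\begin{equation}\label{e:scaled}
\begin{aligned}
\mathcal DX_1&=-g_1+p_0A_0^2+p_1A_1^2+\OO_1(\delta^2),&\qquad\mathcal DX_2&=g_2+\OO_1(\delta^2),\\
\mathcal DX_3&=g_3-p_2A_2^2+\OO_1(\delta^2),&\mathcal DA_j&=l_jA_j+\OO_1(\delta).
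\end{aligned}
\end{equation}
The coefficients are the following functions of $q$:
\begin{gather*}
g_1=\frac{M^*F_1}{M(q_1)F^*},\qquad g_2=\frac{M^*(F_1-F_2)}{M(q_2)F^*},\qquad g_3=\frac{M^*F_2}{M(q_3)F^*},\qquad l_j=\frac{\lambda_j}{2\nu},\\
p_j=\frac{M^*\,\partial_{q_1}\lambda_j}{2m^2M(q_1)}\quad(j=0,1),\qquad p_2=-\frac{M^*\,\partial_{q_3}\lambda_2}{2m^2M(q_3)} .
\end{gather*}
In the static case $A_1$ is absent. When $q-q^*=o(1)$, the coefficients $g_1,p_0,p_1$ are $1+o(1)$, while $g_3,p_2\asymp1$ and $|\nabla_q g_1|\leq C$.

The model for a release is the planar system
\begin{equation}\label{e:model}
\dot\sX=\sA^2-1,\qquad\dot\sA=\sX\sA .
\end{equation}
It has a saddle at $(0,1)$. Fix a solution on the separatrix $\sX=-(\sA^2-1-2\log\sA)^{1/2}$, $0<\sA<1$. As $t\to-\infty$, it tends to the saddle at rate $e^{\sqrt2t}$. As $t\to+\infty$, we have $\sX=-t+O(1)$, and $\sA$ decays like a Gaussian. The reversed solution $(-\sX(-t),\sA(-t))$ is the model for a capture.

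Consider the moving case. Let $\chi:\RR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-m]$ and to $0$ on $[m,\infty)$, with $\|\chi-\sA\|_{C^2}\leq Ce^{-m}$. Let $r=m'/m$. For a parameter $\theta_1\in[\ell/(2\epsilon),2\ell/\epsilon]$, put $\chi_0(\theta)=\chi(\theta)$ and $\chi_1(\theta)=\chi(r(\theta_1-\theta))$. Their supports are disjoint, since $\theta_1\gtrsim1/\delta$. Solve
\begin{equation}\label{e:approx}
\dot\theta=\sqrt{g_1},\qquad\dot X_1=-g_1\big(1-\chi_0(\theta)^2-\chi_1(\theta)^2\big),\qquad\dot X_2=g_2,\qquad X_3=0,
\end{equation}
with $X=0$ while $\theta\leq-m$, and $\theta(0)=0$.

Along this solution $q_1$ is non-increasing, and $q_2$ moves toward $\frac12(q_1+q_3)$. Hence $q-q^*=O(\ell)=o(1)$. The total decrease of $X_1$ is $(1+o(1))\theta_1$, and it depends continuously on $\theta_1$. Choose $\theta_1$ so that it equals $\ell/\epsilon$. Then $q_1=x_{m'}$ once $\theta\geq\theta_1+m$, and $q\to q^*(m',k)$ as $t\to\infty$. Define $T$ by $\theta(T)=\theta_1$, so that
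\[
\epsilon T=(1+o(1))\ell=o(1),\qquad 1/\delta\lesssim T\lesssim1/\delta .
\]
Finally, set
\[
A_j=\sqrt{g_1/p_j}\,\chi_j(\theta)\quad(j=0,1),\qquad A_2=\sqrt{g_3/p_2}.
\]
Call this orbit $(X^\circ,A^\circ)$.

Define the weights $l_0^*(t)=\sX(\min\{t,T\})$, $l_1^*(t)=-l_0^*(T-t)$, and $l_2^*=0$. For perturbations $\eta=(\xi,b)$ of $(X^\circ,A^\circ)$, and for right-hand sides $(h,\tilde h)$ of the $X$ and $A$ equations, we use the norms
\begin{align*}
\|\eta\|&=\sup_t\Big(|\xi|+\sum_j(1+|l_j^*|)|b_j|+|\dot\eta|+\nu|\ddot\eta|\Big),\\
\|(h,\tilde h)\|_*&=\sup_t\big(|h_1|+\beta^{-1}|h_2|+|h_3|+|\tilde h|\big)+\int_0^T|h_1|\,dt .
\end{align*}
If $\|\eta\|\leq1$, then the perturbed path stays in $\mathcal Q$ and satisfies \eqref{e:slow}. The norm used to define $\OO_1$ is $\lesssim\|\cdot\|$. Let $\mathcal R(\eta)$ be the difference of the two sides of \eqref{e:scaled} at the perturbed path. Let $\mathcal L$ be the linearization at $(X^\circ,A^\circ)$ of \eqref{e:scaled} without its $\OO_1$ terms.

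\begin{lemma}\label{l:residual}
We have $\|\mathcal R(0)\|_*\lesssim\delta$. For $\|\eta\|\leq1$, the operator norm of $\mathcal R'(\eta)-\mathcal L$ is $\lesssim\delta+\|\eta\|$.
\end{lemma}

\begin{proof}
Since $T,\beta^{-1}\lesssim1/\delta$, the $\OO_1$ terms and their differentials are $\OO(\delta)$ in $\|\cdot\|_*$. So is $\frac\nu2\partial_t^2(X^\circ,A^\circ)$. Indeed, these second derivatives are $\OO(1)$, with $\ddot X_2^\circ=\OO(\delta)$, and $\ddot X_1^\circ=\OO(\delta)$ outside two intervals of length $O(m)$.

With $\mathcal D$ replaced by $\partial_t$ and the $\OO_1$ terms dropped, the three $X$ equations hold exactly. We check the $A$ equations, noting that the time derivatives of $g_i$ and $p_j$ are $\OO(\delta)$. For $j=2$ we have $l_2=0$ and $\dot A_2^\circ=\OO(\delta)$. On the support of $\chi_0$, \eqref{e:approx} and \eqref{e:Lambda} give $g_1=1+\OO(\delta)$ and
\[
l_0=X_1^\circ+\OO(\delta)=\sX(\theta)+\OO(\delta).
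\]
On the support of $\chi_1$, they give
\[
l_1=r^2\int_\theta^\infty\sqrt{g_1}\,(1-\chi_1^2)\,d\theta'+\OO(\delta)=-r\sqrt{g_1}\,\sX\big(r(\theta_1-\theta)\big)+\OO(\delta).
\]
In both cases \eqref{e:model} yields $\dot A_j^\circ=l_jA_j^\circ+\OO(\delta)$. This proves the first claim.

For the second, it suffices that the second differential of the explicit part of \eqref{e:scaled} be $\OO(1)$. Each derivative in $X$ brings a factor $\epsilon$. The required bound thus follows from $\epsilon/\nu\leq1$, $\epsilon/\beta\lesssim1$, $\epsilon T\leq1$, and $\int_0^T(1+|l_j^*|)^{-2}dt\leq C$ for $j=0,1$.
\end{proof}

\subsection{Linear Theory for the Connections}

\begin{lemma}\label{l:inverse}
The operator $\mathcal L$ has a right inverse of norm $\OO(\delta^{-1/10})$.
\end{lemma}

\begin{proof}
\emph{Step 1: a first-order model.} Consider the system
\begin{equation}\label{e:linmodel}
\begin{gathered}
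\dot\xi_1-2\sA(t)b_0-2\sA(T-t)b_1=h_1,\\
\dot b_0-l_0^*b_0-\sA(t)\xi_1=\tilde h_0,\qquad\dot b_1-l_1^*b_1-\sA(T-t)\xi_1=\tilde h_1,\\
\dot\xi_2+\beta\big(\xi_2-\tfrac12(\xi_1+\xi_3)\big)=h_2,\qquad\dot\xi_3+c_1b_2=h_3,\qquad\dot b_2+c_2\xi_3=\tilde h_2,
\end{gathered}
\end{equation}
with positive constants $c_1,c_2\asymp1$. In this step and the next we allow $L^\infty$ data and omit the term $\nu|\ddot\eta|$ from the norm. We claim that \eqref{e:linmodel} has a right inverse bounded independently of $m$.

The system for $(\xi_3,b_2)$ is hyperbolic with constant coefficients. Once $\xi_1$ and $\xi_3$ are known, $\xi_2$ is found by integrating from $-\infty$. For the other unknowns, first consider
\begin{equation}\label{e:half}
\dot\xi=2\sA b+h,\qquad\dot b=\sX b+\sA\xi+\tilde h\qquad\text{on }(-\infty,T/2].
\end{equation}
The coefficient matrix tends to a hyperbolic matrix as $t\to-\infty$. So on $(-\infty,0]$ there is a bounded linear solution operator in the supremum norm. Continue the solution forward. For $t\geq0$ we have $-\sX\asymp1+t$, so
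\[
(1+t)|b(t)|\leq C\big(|b(0)|+\sup_{[0,t]}|\xi|+\sup|\tilde h|\big).
\]
As $\sA\in L^1(0,\infty)$, Gronwall's inequality bounds $|\xi|+(1+|\sX|)|b|$ by a constant times $\sup(|h|+|\tilde h|)+\int_0^{T/2}|h|$.

Use this to define $(\xi_1,b_0)$ for $t\leq T/2$, ignoring the term $\sA(T-t)b_1$. For $t\geq T/2$, ignore the term $\sA(t)b_0$. The substitution $t\mapsto T-t$, $\xi_1\mapsto-\xi_1$ turns the equations for $(\xi_1,b_1)$ into \eqref{e:half}, so we can solve them too. The homogeneous version of \eqref{e:half} has the solution $(\dot\sX,\dot\sA)$, which is bounded in our norm and has $\dot\sX(T/2)=-1+o(1)$. Adding a multiple of it on one side makes $\xi_1$ continuous at $T/2$. Then continue $b_0$ forward and $b_1$ backward from $T/2$ by their own equations. These are the stable directions, so $(1+|l_j^*|)|b_j|$ stays bounded. The ignored terms have norm $o(1)$, and a Neumann series proves the claim.

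\emph{Step 2: the first-order operator.} Let $\mathcal L_1$ be $\mathcal L$ with $\mathcal D$ replaced by $\partial_t$. Since $\dot\theta=1+o(1)$, along the orbit we have, for $j=0,1$,
\[
l_j-l_j^*=o(1)(1+|l_j^*|),\qquad\partial_{X_1}l_j=1+o(1).
\]
The differences $A_0^\circ-\sA(t)$ and $A_1^\circ-\sA(T-t)$ are $o(1)$ in $L^\infty(\RR)\cap L^1(0,T)$. So is $\nabla_X(-g_1+p_0A_0^2+p_1A_1^2)$, because $|\nabla_Xg_1|\leq C\epsilon$, $\epsilon T=o(1)$, and $\nabla_Xp_j=\OO(\delta)$. Next, $\nabla_Xg_2=\beta\big((\frac12,-1,\frac12)+o(1)\big)$. The coefficients of the equations for $(\xi_3,b_2)$ are within $o(1)$ of those in \eqref{e:linmodel}, for suitable $c_1,c_2$. Thus $\mathcal L_1$ differs from \eqref{e:linmodel} by an operator of norm $o(1)$, and it has a right inverse of norm at most $C$. Its coefficients are continuous, so continuous data give $C^1$ solutions.

\emph{Step 3: the second derivatives.} Let $\|(h,\tilde h)\|_*\leq1$, and let $\bar\eta$ be the solution from Step 2. Put $\eta=(1+\frac\nu2\partial_t)^{-1}\bar\eta$, the convolution of $\bar\eta$ with $\frac2\nu e^{-2t/\nu}1_{t>0}$. Then
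\[
\|\eta\|\leq C,\qquad\mathcal D\eta=\partial_t\bar\eta,\qquad\eta-\bar\eta=-\tfrac\nu2\dot\eta .
\]
Hence $\mathcal L\eta-(h,\tilde h)$ is $\OO(\delta)$ in $\|\cdot\|_*$, apart from the terms $\frac14\lambda_j\dot b_j$ in the equations for $b_0$ and $b_1$. Split each of these into a part of size $O(\delta^{1/10})$ and a part $h^\sharp_j=\OO(1)$ supported where $|\lambda_j|\geq\delta^{1/10}$. It remains to remove $h_j^\sharp$.

Along the orbit, $\lambda_0\leq0\leq\lambda_1$ and $\partial_\tau\lambda_j=\OO(\delta^2)$. Let $\hat\lambda_0=\min\{\lambda_0,-\frac12\delta^{1/10}\}$ and $\hat\lambda_1=\max\{\lambda_1,\frac12\delta^{1/10}\}$. For a constant $\lambda\neq0$, the Green's function of $D-\lambda$ has $L^1$ norm at most $C/\min\{1,|\lambda|\}$. Freezing coefficients as in Lemma \ref{l:linear}, we can therefore solve
\[
(D-\hat\lambda_j)b_j^\sharp=2\nu h_j^\sharp,\qquad\|b_j^\sharp\|_{C^2}\lesssim\delta^{9/10},
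\]
where derivatives are taken in $\tau$. Multiply $b_j^\sharp$ by a cutoff function of $\lambda_j/\delta^{1/10}$ which equals $1$ on the support of $h_j^\sharp$ and vanishes where $\hat\lambda_j\neq\lambda_j$. This creates an error $\OO(\delta)$ in $\|\cdot\|_*$, and the product has $\|\cdot\|$ norm $\OO(\delta^{-1/10})$. It does not enter the other equations, since $A_j^\circ$ is supported where $\lambda_j=\OO(\delta)$. Subtracting it from $b_j$, we get an approximate right inverse of norm $\OO(\delta^{-1/10})$ with error $\OO(\delta^{1/10})$. A Neumann series finishes the proof.
\end{proof}

A \emph{connection} from $\Phi$ to $\Phi'$ is a solution of \eqref{e:HM} with bounded gradient which tends to the $\tau$-independent solution $\Phi$ as $\tau\to-\infty$, and to the $\tau$-independent solution $\Phi'$ as $\tau\to+\infty$. The convergence is automatically smooth.

\begin{proposition}\label{p:connections}
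For every admissible $(m,k)$ with $m$ large, there is a harmonic map $\Phi_{m,k}:S^3\to S^3$ which is regular as a solution of \eqref{e:HM}. There are regular connections from $\Phi_{m,k}$ to $\Phi_{m+2K,k}$ and to $\Phi_{m,k+2K}$, provided the new pair is admissible. For each of these connections $u$ there is a path $q(\tau)$ such that
\begin{equation}\label{e:shape}
\sup_\tau\Big(\|u(\tau)-U_{q(\tau)}\|_{C^1(S^3)}+\|u_\tau(\tau)\|_{C^0(S^3)}+|q(\tau)-q^*(m,k)|\Big)=o(1).
\end{equation}
\end{proposition}

\begin{proof}
In the static case, take the constant approximate solution $X=0$, $A_0=1$, $A_2=\sqrt{g_3/p_2}$. Use the norms above with $T=0$ and $l_j^*=0$. Lemma \ref{l:residual} still holds. Up to $o(1)$, the operator $\mathcal L_1$ consists of two hyperbolic blocks with constant coefficients and the stable equation for $\xi_2$. So it is bijective, with bounded inverse. Also $1+\frac\nu2\partial_t:C^2_b\to C^1_b$ is bijective, and $\lambda_j(q^*)=0$. The first part of Step 3 therefore shows that $\mathcal L$ is bijective with bounded inverse. Hence $\mathcal R$ has exactly one zero with $\|\eta\|\leq\delta^{1/2}$, and $\mathcal R'$ is invertible there. By translation invariance this zero is constant. Proposition \ref{p:reduction} gives $\Phi_{m,k}$.

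In the moving case, Lemmas \ref{l:residual} and \ref{l:inverse} and the contraction principle give a zero of $\mathcal R$ with $\|\eta\|\lesssim\delta^{9/10}$, at which $\mathcal R'$ has a bounded right inverse. Proposition \ref{p:reduction} gives a regular solution $u$, and \eqref{e:shape} holds.

To identify its limits, note that $\langle u,Z_i(q)\rangle=0$ and $a_j=\langle u,\psi_jE_3\rangle$. The Jacobian in $q$ of the first three equations is $-\langle Z_i,Z_j\rangle+\OO(\delta)$, which is invertible. So $q$, $a$, and $v$ have bounded derivatives of all orders, and we may take subsequential limits of their translates as $\tau\to+\infty$. Since $|l_0^*|\gtrsim1/\delta$ for $t\geq T$, any such limit has $\|a_0\|_{C^2}\lesssim\delta^2$. Absorb $a_0\psi_0E_3$ into $v$. The limit then has the form \eqref{e:ansatz} for the static case of $(m',k)$, with $\|v\|_\XX\lesssim\delta^2$. The approximate orbit tends to $q=q^*(m',k)$, $a_1=\sqrt{F_1}/m'$, $a_2=\sqrt{F_2}/k$, which is the static approximate solution for $(m',k)$. So the limit is within $\OO(\delta^{9/10})$ of that solution in the static norm. By the uniqueness in Proposition \ref{p:reduction} and in the first paragraph, it is $\Phi_{m',k}$. The same argument applied to $a_1$ shows that $u\to\Phi_{m,k}$ as $\tau\to-\infty$.

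Finally, exchange $z_1$ and $z_2$, conjugate the factor $\CC$ of the target, and reverse its first factor $\RR$. This preserves equivariance and sends $U_q$ to $U_{(-q_3,-q_2,-q_1)}$. By uniqueness it sends $\Phi_{k,m}$ to $\Phi_{m,k}$. So it turns the connection from $\Phi_{k,m}$ to $\Phi_{k+2K,m}$ into one from $\Phi_{m,k}$ to $\Phi_{m,k+2K}$.
\end{proof}

\section{The Example: Non-Unique Tangent Maps}\label{s:example}

No uniformity in $m$ is needed to join connections, since we may wait between them for as long as we like.

\begin{lemma}[gluing]\label{l:glue}
Let $u^1$ and $u^2$ be regular connections from $\Phi^0$ to $\Phi^1$ and from $\Phi^1$ to $\Phi^2$, where $\Phi^0$ and $\Phi^2$ are regular. Given $\varepsilon>0$, for all large $R$ there is a regular connection $u$ from $\Phi^0$ to $\Phi^2$ with
\[
\|u-u^1\|_{C^1(\{\tau\leq R\})}+\|u-u^2(\cdot-2R)\|_{C^1(\{\tau\geq R\})}\leq\varepsilon .
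\]
\end{lemma}

\begin{proof}
Interpolate between $u^1$ and $u^2(\cdot-2R)$ on $\{|\tau-R|\leq1\}$, and normalize to get a map $\bar u$ into $S^3$. As $R\to\infty$, the $C^2$ distance from $\bar u$ to $u^1$ on $\{\tau\leq3R/2\}$ tends to zero. So does its distance to $u^2(\cdot-2R)$ on $\{\tau\geq R/2\}$. In particular, $\bar u$ solves \eqref{e:HM} up to an error tending to zero in $\YY$.

Given $h\in\YY$, split it into parts supported in $\{\tau\leq R+1\}$ and $\{\tau\geq R-1\}$. Identify nearby bundles by projection. By the open mapping theorem, we can solve for these parts with the linearizations at $u^1$ and $u^2(\cdot-2R)$, with bounds independent of $R$. Cut off the first solution across $[R+1,3R/2]$ and the second across $[R/2,R-1]$, and add. The error divided by $\|h\|$ tends to zero as $R\to\infty$. Iterating, we find that the linearization at $\bar u$ is onto, with a bound independent of $R$. The nonlinear terms obey quadratic estimates independent of $R$. Newton's iteration therefore gives a regular solution $u$ with $\|u-\bar u\|_\XX\to0$.

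It remains to identify the limits. Let $\Phi$ be $\Phi^0$ or $\Phi^2$. Its Jacobi operator on $S^3$ has no equivariant kernel. Indeed, if $e\neq0$ were in the kernel, a solution of $L_\Phi V=e$ would satisfy $D\langle V,e\rangle=\langle e,e\rangle$, which is impossible for $V\in\XX$. Since $D-\lambda$ has no non-zero bounded null solutions for real $\lambda\neq0$, it follows that $L_\Phi$ is bijective. Thus $\Phi$ is an isolated solution of \eqref{e:HM} in $\XX$. For large $R$, every limit of translates of $u$ toward the corresponding end is close to $\Phi$, and hence equals $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Choose admissible pairs $(m_j,k_j)$, $j\geq0$, with $m_0$ large, such that each is obtained from the last by adding $2K$ to one entry, and such that the set of limit points of $y_j=\frac12\log(k_j/m_j)$ is $I$. To do so, raise $k$ until $y_j>\max I$, then raise $m$ until $y_j<\min I$, and repeat. The steps of $y_j$ tend to zero. Let $c_j$ be the connection from $\Phi_{m_j,k_j}$ to $\Phi_{m_{j+1},k_{j+1}}$ given by Proposition \ref{p:connections}.

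Put $u_1=c_0$. Obtain $u_{j+1}$ by gluing $u_j$ to $c_j$ with Lemma \ref{l:glue}, using $\varepsilon=2^{-j}$ and some $R=R_j\geq R_{j-1}+1$, where $R_0=0$. The maps $u_j$ converge in $C^1$ on every half-cylinder $\{\tau\leq\tau_0\}$. The limit $u$ is a smooth solution of \eqref{e:HM} with bounded gradient on $\{\tau\leq0\}$. On $\{R_j\leq\tau\leq R_{j+1}\}$, it is within $2^{1-j}$ of a translate of $c_j$ in $C^1$. By \eqref{e:shape}, there are points $q(\tau)$ such that, uniformly for $\tau\in[R_j,R_{j+1})$ as $j\to\infty$,
\begin{equation}\label{e:final}
\begin{gathered}
\|u(\tau)-U_{q(\tau)}\|_{C^1(S^3)}+\|u_\tau(\tau)\|_{C^0(S^3)}\to0,\\
q_1(\tau)\to-\infty,\qquad q_2(\tau)-y_j\to0,\qquad q_3(\tau)\to+\infty .
\end{gathered}
\end{equation}

View $u$ as a map on $\RR^4$. It is smooth and harmonic off the origin, and $|\nabla u|\leq C/|z|$ near the origin. Cutting off test fields near $0$ shows that $u$ is stationary harmonic on $\RR^4$. Stationarity with respect to dilations gives
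\[
\Theta(e^\tau)=\frac12\int_{S^3}\big(|\nabla u(\tau)|^2-|u_\tau(\tau)|^2\big).
\]
Since $\int_{S^3}W_x=16\pi^2d$, Lemma \ref{l:chain}(i) and \eqref{e:final} show that $\Theta(e^\tau)\to24\pi^2d$. By monotonicity, $\Theta\leq24\pi^2d$.

Let $\tau_i\to\infty$. Along a subsequence, $q_2(\tau_i)\to y$ for some $y\in I$, and every $y\in I$ arises in this way. Then $\alpha_{q(\tau_i)}\to\pi-Q(s-y)$ locally uniformly in $s$. By \eqref{e:final}, $u(e^{\tau_i}\,\cdot)\to\Omega_y$ locally uniformly on $\{z_1z_2\neq0\}$. The energy bound gives weak convergence in $W^{1,2}_{\rm loc}(\RR^4)$. Thus the tangent maps at infinity are exactly the $\Omega_y$ with $y\in I$.
\end{proof}

\section{Open Questions}\label{s:questions}

Our construction has a preferred direction. Each time a bubble shrinks past a threshold, the link gains an unstable mode, and this supplies the free parameter that sets the time of release. Toward a finite singular point, the same crossing would impose a condition.

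\begin{question}
Does a stationary harmonic map into a round sphere have a unique tangent map at every point of its domain?
\end{question}

The ripples that hold the bubbles use the direction normal to $S^2\subset S^3$, and they exist because the bubbles are unstable in that direction.

\begin{question}
Are tangent maps at infinity unique for stationary harmonic maps into $S^2$ with bounded normalized energy? Are they unique for energy minimizing maps into round spheres?
\end{question}

\end{document}
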